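\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\theenumi}{\alph{enumi}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\bCP}{\overline{\mathbb{CP}}{}^2}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\ul}{\underline}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Bor}{\operatorname{Bor}^0_{2+1+1}}
\newcommand{\Floer}{\operatorname{Floer}^{\#}}
\newcommand{\Fuk}{\operatorname{Fuk}^{\#}}

\begin{document}

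\title[Floer field theory in dimension four]{Floer field theory in dimension four\\ for coprime rank and degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Floer field theories of Wehrheim and Woodward to dimension $2+1+1$, for every coprime rank and degree and with coefficients mod two. A four-dimensional bordism with corners is sent to a quilted Floer class, and hence to a natural transformation between functors of extended Fukaya categories. The class counts holomorphic quilts whose seams are the folds of a Morse $2$-function, and it is compatible with both kinds of gluing. The resulting invariants of closed four-manifolds satisfy a blow-up formula, a vanishing theorem and a knot surgery formula. They detect exotic smooth structures in every rank.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Donaldson's invariants of a closed four-manifold can be computed by cutting it along a three-manifold and pairing classes in instanton Floer homology. It has long been expected that one can cut once more, along surfaces, and that the whole structure is then governed by the symplectic geometry of moduli spaces of flat connections. For coprime integers $r\ge 2$ and $d$, Wehrheim and Woodward \cite{WW} carried out the part of this program in dimension $2+1$. To a closed connected surface $X$ they attach the moduli space $M(X)$ of central curvature connections of rank $r$ and degree $d$ with fixed determinant. To a connected bordism $Y$ they attach a sequence $\ul L(Y)$ of Lagrangian correspondences, and so a functor
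\[ \Phi(Y):\Fuk(M(X_-))\to\Fuk(M(X_+)) .\]
Their paper ends by asking for an extension to four-manifolds \cite[Remark 4.4.3]{WW}. Wehrheim \cite{Weh} proposed to obtain one by reading a generic map from a four-manifold to a surface as a quilt, in the spirit of Perutz's matching invariants \cite{Per}. Gay and Kirby \cite{GK} found the moves relating two such maps. It remained to assign Floer classes to the cusps and crossings of the map in such a way that the quilt count survives the moves.

In this paper we construct the extension, over $\F$, for all coprime $r$ and $d$. Theorem \ref{main} gives a $2$-functor
\[ Z:\Bor\to\Floer \]
from the $2$-category of connected surfaces, three-dimensional bordisms and four-dimensional bordisms with corners, all carrying line bundles, to the symplectic $2$-category of \cite{WWcat}. In particular a four-manifold $W$ from $Y_0$ to $Y_1$ determines a natural transformation $\Phi(Y_0)\to\Phi(Y_1)$ up to homotopy.

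The theory also gives numerical invariants. Let $W$ be closed and simply connected, and let $c,x\in H^2(W;\Z)$ satisfy $x^2=0$ and $\gcd(c\cdot x,r)=1$. We obtain a diffeomorphism invariant $Z_r(W,c,x)\in\F$ (Theorem \ref{closed}). It is unchanged by blowing up, and it vanishes for primitive $x$ on connected sums $N\#\CP$ and $N\#(S^2\times S^2)$ with $b^+(N)>0$. For the elliptic surfaces $E(n)$ with fibre class $x_0$, and for their knot surgeries $E(n)_K$ along a rim torus, Theorems \ref{elliptic} and \ref{knot} give
\[ Z_r(E(n),c,x_0)=1,\qquad Z_r(E(n)_K,c,x_0)=\prod_{j=1}^{r-1}\Delta_K(e^{2\pi i j/r})\pmod 2 .\]
The second formula requires that $c$ have degree prime to $r$ on the rim torus and that the product be non-zero. It agrees mod two with Kronheimer's gauge-theoretic formula \cite{Kr}. It follows that every $Z_r$ distinguishes $E(3)$ from $5\CP\#29\bCP$, and that $Z_3$ distinguishes the $K3$ surface from its knot surgery by the trefoil. These pairs are known to be exotic. Here they are distinguished by holomorphic curves in the spaces $M(X)$ alone.

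We do not check the moves by computing quilts. Instead we observe that the isomorphisms between algebraic and geometric compositions, and their inverses, cost no energy. We show that an isomorphism with this property, out of a connected Lagrangian, is the unique class of least degree among all classes of non-negative energy. This description involves only a cyclic sequence of correspondences, and not its division into source and target. It therefore assigns a single class to each cusp or crossing, which is invertible in every direction in which the vertex can be read as a Cerf move. In suitable coordinates both sides of each Gay--Kirby move are composites of such isomorphisms, and so they agree. The classes play the role of the top generators of Ozsv\'ath and Szab\'o \cite{OS}, and our use of positivity of energy is in the spirit of Biran and Cornea \cite{BC}.

Earlier results in dimension four concern rank two and cobordisms between closed three-manifolds. Cazassus \cite{Caz} and Horton \cite{Hor} constructed cobordism maps for two other versions of symplectic instanton homology. Recently Wuebben \cite{Wu} constructed them for the rank two torus-summed groups of \cite{WW}. He deduces their invariance from a comparison with instanton homology that extends the Atiyah--Floer isomorphism of Daemi, Fukaya and Lipyanskiy \cite{DFL}. Our construction uses no instantons, works in all ranks, and includes corners and closed four-manifolds. We do not treat signs, and we do not prove that our invariants equal those of gauge theory.

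Section \ref{topology} collects the topology, and Section \ref{moduli} the facts about moduli spaces. The field theory is constructed in Section \ref{quilts}. Section \ref{closedsec} contains the computations for closed four-manifolds.

\section{Field theories via connected Morse $2$-functions}\label{topology}

We fix coprime integers $r\ge2$ and $d$. The manifolds to which we assign invariants are smooth, compact and oriented, and each carries a Hermitian line bundle $\ell$. Diffeomorphisms and boundary identifications are understood to be covered by isomorphisms of these bundles.

\subsection{Field theories}

A Morse function from a three-manifold to an interval or a circle is \emph{admissible} if its critical points are interior and have index $1$ or $2$, its critical values are distinct, and its fibres are connected. On a bordism we require the two boundary surfaces to be the fibres over the endpoints. Every connected bordism between connected surfaces has such a function \cite[Theorem 1.3]{GK}.

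\begin{definition}{\rm (Connected bordism $2$-category)} Let $\Bor$ be the weak $2$-category whose
\begin{enumerate}
\item objects are closed connected surfaces $X$ on which $\ell$ has degree $d$;
\item $1$-morphisms are connected bordisms $Y$ from $X_-$ to $X_+$, equipped with an admissible Morse function $f:Y\to[0,1]$;
\item $2$-morphisms from $(Y_0,f_0)$ to $(Y_1,f_1)$ are connected four-manifolds $W$ with corners, whose boundary is identified with the union of $\overline{Y}_0$, $Y_1$ and $[0,1]\times X_\pm$, up to diffeomorphism relative to the boundary.
\end{enumerate}
Vertical composition is gluing along a bordism $Y$, and horizontal composition is gluing along a side $[0,1]\times X$.
\end{definition}

The $2$-morphisms ignore the Morse functions. Forgetting these functions is therefore an equivalence with the usual $2$-category of connected bordisms with line bundle.

\subsection{Cerf squares and moves}

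\begin{definition} Let $F:W\to S$ be a map from a four-manifold to a compact oriented surface.
\begin{enumerate}
\item {\rm (Cerf squares)} A \emph{Cerf square} is a square $D=[0,1]^2\subset S$ with an identification $F^{-1}(D)=[0,1]\times Y$ under which
\[ F(t,y)=(t,f_t(y)).\]
Here $f_t$ is a generic path of functions on a bordism $Y$. We require $f_t$ to be admissible except at finitely many interior times, at each of which there is one birth, death or crossing of critical values.
\item {\rm (Admissible maps)} The map $F$ is \emph{admissible} if every point of $S$ has a Cerf square as a neighborhood, and $\partial W=F^{-1}(\partial S)\to\partial S$ is an admissible Morse function over each boundary circle.
\end{enumerate}
\end{definition}

These are the indefinite, fibre-connected Morse $2$-functions of \cite{GK}. The critical values form a graph in $S$. Its \emph{edges} are arcs and circles of folds, and its \emph{vertices} are cusps and crossings. We orient the regular fibres so that the orientation of $W$ is that of the base times the fibre.

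\begin{theorem}\label{gk}{\rm (Gay--Kirby \cite[Theorems 1.1, 1.2 and Section 2]{GK})}
Let $W$ and $S$ be connected. Let $F:W\to S$ be surjective on $\pi_1$ and restrict to an admissible Morse function $\partial W\to\partial S$.
\begin{enumerate}
\item $F$ is homotopic relative to the boundary to an admissible map.
\item Any two such admissible maps are joined, relative to the boundary, by a homotopy that is admissible except at finitely many times. At these times the graph undergoes an eye, merge, swallowtail, cusp--fold, Reidemeister II or Reidemeister III move.
\end{enumerate}
Each move takes place in a square over which the homotopy has the form $(t,y)\mapsto(t,f_{s,t}(y))$, where the critical points of $f_{s,t}$ are those of the standard two-parameter model of the move. This square is a Cerf square both before and after the move.
\end{theorem}

\begin{definition}{\rm (Short bordisms)} An admissible Morse function on a bordism is \emph{reduced} if all its critical points of index $2$ lie below all those of index $1$. A bordism is \emph{short} if it admits a reduced function.
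\end{definition}

This order is opposite to that of a Heegaard splitting. A short bordism is obtained from $[0,1]\times X_0$, with $X_0$ connected, by attaching $1$-handles on both sides. A function with at most one critical point is reduced, and so is the restriction of a reduced function to the region between two regular levels.

\begin{lemma}\label{local}{\rm (Vertices and moves are short)}
\begin{enumerate}
\item Suppose that a Cerf square contains one vertex, and only the edges ending there. Then $Y$ is short, and $f_0,f_1$ have at most two critical points.
\item For each move, one of the functions $f_{s,t}$ occurring before or after the move is reduced.
\end{enumerate}
\end{lemma}

\begin{proof}
On one side of a cusp there are no critical points. On the two sides of a crossing the same two critical points occur in the two possible orders, and at least one of these orders is reduced. This proves (a).

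The eye, merge, swallowtail and cusp--fold models each contain a function with at most one critical point. In a Reidemeister II move the two critical points occur in both orders. In a Reidemeister III move the differences of the three critical values vanish along three pairwise transverse curves through the origin of the $(s,t)$-plane. These cut out six sectors, so that all six orders occur.
\end{proof}

\section{Central curvature connections}\label{moduli}

\subsection{Moduli spaces}

Put $G=SU(r)$, $\g=\mathfrak{su}(r)$ and $\zeta=e^{2\pi i/r}$.

\begin{definition}{\rm (Moduli spaces with determinant $\ell$)} For a connected manifold $N$, let $\hat N$ be the unit circle bundle of $\ell$. Let $R(N)$ be the set of homomorphisms $\rho:\pi_1(\hat N)\to G$ that send the fibre to $\zeta\cdot\mathrm{Id}$, and put $M(N)=R(N)/G$. We write $H^*(N;\rho)$ for the cohomology of $N$ with coefficients in the local system $\g$ defined by $\rho$.
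\end{definition}

This is the holonomy description of the moduli space of central curvature connections of rank $r$ and determinant $\ell$. It is contravariant for maps covered by isomorphisms of line bundles, and homotopic maps act in the same way. In particular an automorphism $u:N\to U(1)$ of $\ell$ acts through multiplication by a character $\zeta^{\pm[u]}$, where $[u]\in H^1(N;\Z)$. This action need not be trivial, which is why we keep track of $\ell$.

\begin{theorem}{\rm (Moduli spaces for surfaces \cite{AB}, \cite[Theorem 3.3.3]{WW})}
Let $X$ be an object of $\Bor$. Every $\rho\in R(X)$ has stabilizer the centre of $G$, and $H^0(X;\rho)=H^2(X;\rho)=0$. The space $M(X)$ is empty in genus zero and a point in genus one. In positive genus it is a compact, connected, simply connected manifold with tangent spaces $H^1(X;\rho)$. The form $\omega(a,b)=-\int_X\operatorname{tr}(a\wedge b)$ is symplectic, $c_1=2r[\omega]$, and all Chern numbers of spheres are even.
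\end{theorem}

Suppose that $Y=Y_1\cup_XY_2$ with $X$ such a surface. Since stabilizers over $X$ are central and $H^0(X;\rho)=0$, the van Kampen and Mayer--Vietoris theorems give
\begin{equation}\label{glue}
\begin{split}
M(Y)&=M(Y_1)\times_{M(X)}M(Y_2),\\
H^1(Y;\rho)&=H^1(Y_1;\rho)\times_{H^1(X;\rho)}H^1(Y_2;\rho).
\end{split}
\end{equation}

\subsection{Moduli spaces for short bordisms}

The next two lemmas are a variant of the verification of the Cerf relations in \cite[Sections 3.4, 3.5]{WW}.

\begin{lemma}\label{short}{\rm (Correspondences for short bordisms)} Let $Y$ be a short bordism. Then $M(Y)$ is either empty or a connected, simply connected manifold with tangent spaces $H^1(Y;\rho)$. Restriction embeds it as a Lagrangian correspondence
\[ L(Y)\subset M(X_-)^-\times M(X_+).\]
\end{lemma}

\begin{proof}
Let $Y$ be obtained from $[0,1]\times X_0$ by attaching $k$ one-handles. Then $R(Y)\cong R(X_0)\times G^k$. Hence $M(Y)$ is a bundle over $M(X_0)$ with fibre $G^k$, and the first claim follows.

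Write $Y=C_-\cup_{X_0}C_+$, where $C_\pm$ is the compression body containing $X_\pm$. The map $\pi_1(X_\pm)\to\pi_1(C_\pm)$ is onto. So restriction from $C_\pm$ to $X_\pm$ is injective both on moduli spaces and on $H^1$. By \eqref{glue}, restriction from $Y$ to its boundary is an injective immersion. The image is Lagrangian by Poincar\'e--Lefschetz duality \cite[Corollary 3.2.5]{WW}.
\end{proof}

Recall that a geometric composition of correspondences is \emph{embedded} if the fibre product is transverse and injects into the product of the outer manifolds.

\begin{lemma}\label{embedded}{\rm (Compositions of short bordisms)} If $Y_1$, $Y_2$ and $Y=Y_1\cup_XY_2$ are short, then $L(Y_1)\circ L(Y_2)$ is embedded and equals $L(Y)$.
\end{lemma}

\begin{proof}
By \eqref{glue} and Lemma \ref{short}, the fibre product injects into $M(X_-)\times M(X_+)$ with image $L(Y)$, and the fibre product of the tangent spaces injects as well. Thus there is no non-zero $v\in TM(X)$ with $(0,v)\in TL(Y_1)$ and $(v,0)\in TL(Y_2)$. The space of such $v$ is the symplectic complement of the sum of the projections of $TL(Y_1)$ and $TL(Y_2)$ to $TM(X)$. So the fibre product is transverse.
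\end{proof}

Given an admissible function $f$ on $Y$, cut $Y$ along one regular level between each pair of consecutive critical values. The pieces are short, and we write $\ul L(Y,f)$ for the resulting sequence of correspondences. Different choices of levels are canonically identified by isotopy. A circle-valued function gives a cyclic sequence in the same way.

\section{Natural transformations for bordisms via quilts}\label{quilts}

\subsection{Quilted Floer theory}

In this section symplectic manifolds are compact, with $c_1=2r[\omega]$ and even Chern numbers. Lagrangian correspondences are compact. Both are assumed to be connected and simply connected, or else empty. All Maslov numbers are then divisible by four, and the monotonicity hypotheses of the papers cited below hold.

A \emph{quilt} $Q$ is a closed oriented surface with finitely many punctures, called incoming and outgoing \emph{ends}, and with disjoint \emph{seams}, which are circles or arcs joining ends. The complementary \emph{patches} are labelled by symplectic manifolds, and the seams by correspondences between the adjacent labels. Each end determines a cyclic sequence $\ul L$, with quilted Floer cohomology $HF(\ul L)$ over $\F$ \cite{WWq}. Seams labelled by diagonals may be inserted or deleted without changing any moduli space. We use them to treat sequences of length zero.

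\begin{theorem}\label{ww}{\rm (Wehrheim--Woodward \cite{WWp,WWcat,WWi})}
\begin{enumerate}
\item {\rm (Quilt invariants)} Counting index zero solutions of the perturbed Cauchy--Riemann equation on $Q$ gives a map $\Phi_Q$ from the tensor product of the groups of the incoming ends to that of the outgoing ends. It depends only on the labelled isotopy class of $Q$. Gluing of ends corresponds to composition.
\item {\rm (Symplectic $2$-category)} Symplectic manifolds, sequences of correspondences, and the groups $\Hom(\ul L,\ul L')=HF(\ul L,\ul L'^t)$ form a $2$-category $\Floer$. Identities are the invariants of discs with parallel seams. The two compositions are the invariants of discs with two incoming punctures, placed one after the other along the seams or side by side.
\item {\rm (Strip shrinking)} Suppose that $L_{02}=L_{01}\circ L_{12}$ is embedded. Replacing $(L_{01},L_{12})$ by $L_{02}$ in a cyclic sequence induces a canonical isomorphism of Floer groups. When the middle strip is narrow and carries no Hamiltonian term, it is the identity on generators. These isomorphisms intertwine the invariant of a quilt having such a strip as a patch with that of the quilt with the patch removed. The classes corresponding to $1_{L_{02}}$ are mutually inverse isomorphisms between $(L_{01},L_{12})$ and $L_{02}$.
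\end{enumerate}
\end{theorem}

We shall keep track of energy. The \emph{topological energy} $\cE(u)$ of a map $u$ is its symplectic area, corrected by the integrals of the Hamiltonians along its limits. It is a homotopy invariant and is additive under gluing. For a solution, the energy identity reads
\begin{equation}\label{energy}
\cE(u)=\tfrac12\int|du-\mathcal Y(u)|^2-\int\mathcal R(u),
\end{equation}
where $\mathcal Y$ is the Hamiltonian term and $\mathcal R$ is its curvature \cite[Section 2]{WWp}.

Let $\Lambda$ be the ring of finite sums of powers $q^a$, $a\in\R$, over $\F$. Weighting each solution by $q^{\cE(u)}$ defines groups $HF(\ul L;\Lambda)$ and maps $\Phi_Q$ over $\Lambda$. Groups for different perturbation data are identified by the weighted continuation maps. Theorem \ref{ww} holds over $\Lambda$. For (a) and (b) this follows from homotopy invariance and additivity of $\cE$. For (c), the bijection of moduli spaces in \cite{WWi} makes a solution constant across the narrow strip and then corrects it by a small vector field, and so it preserves $\cE$.

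Because all labels are simply connected, two maps with the same limits differ up to homotopy by spheres in the patches. Hence
\begin{equation}\label{mono}
\ind(u)-4r\,\cE(u)\ \text{ depends only on the limits of }u .
\end{equation}
Any two generators $x,y$ of a Floer complex are joined by a continuous quilted cylinder $u$, with input $x$ and output $y$. So there is a real function $\delta$ on generators, unique up to a constant, with $\ind(u)-4r\cE(u)=\delta(y)-\delta(x)$. We grade $HF(\ul L;\Lambda)$, up to an overall shift, by
\[ \deg(q^ax)=\delta(x)+4ra .\]
By \eqref{mono} every $\Phi_Q$ is homogeneous. Setting $q=1$ recovers the theory over $\F$.

\begin{remark}\label{practical}
\begin{enumerate}
\item {\rm (Flat families of labels)} We allow a patch to carry a flat bundle of symplectic manifolds, and a seam a flat family of correspondences. Solutions are then sections. This is only a notational device. Cut the patches into discs by extra seams running between ends, and label these by the graphs of the holonomies. The result is an ordinary quilt with the same moduli spaces. Any ends needed for this are created by puncturing a seam and inserting the identity.
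\item {\rm (Counting solutions of zero energy)} Suppose that $\mathcal R=0$ and that the index zero maps with given limits have $\cE=0$. By \eqref{energy} the solutions satisfy $du=\mathcal Y(u)$. If they are regular, then their number is the corresponding coefficient of $\Phi_Q$, since under a small perturbation there is no energy available for bubbling or breaking. If instead $\cE<0$, the coefficient vanishes.
\end{enumerate}
\end{remark}

\subsection{Canonical classes}

\begin{definition}
\begin{enumerate}
\item {\rm (Effective classes)} A homogeneous class in $HF(\ul L;\Lambda)$ is \emph{effective} if for each $\eps>0$, and for all sufficiently $C^1$-small regular Hamiltonian perturbations, it has a representative in which every exponent of $q$ is at least $-\eps$.
\item {\rm (Canonical classes)} A non-zero effective class $\theta\in HF(\ul L;\Lambda)$ is \emph{canonical} if every other non-zero effective class has strictly larger degree. If the group vanishes, we call $0$ canonical.
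\item {\rm (Tight isomorphisms)} An invertible $2$-morphism over $\Lambda$ is \emph{tight} if both it and its inverse are effective. A sequence of correspondences is \emph{simple} if it is tightly isomorphic to a single correspondence.
\end{enumerate}
\end{definition}

A canonical class is unique if it exists. It depends only on the cyclic sequence.

\begin{lemma}\label{effective}{\rm (Properties of effective classes)}
\begin{enumerate}
\item Effectivity may be checked along one sequence of Hamiltonians tending to zero, using any strip widths and almost complex structures.
\item If $Q$ has one outgoing end, then $\Phi_Q$ takes effective classes to an effective class. In particular identities are tight, and vertical and horizontal composites of tight isomorphisms are tight.
\item The isomorphisms $(L_{01},L_{12})\cong L_{02}$ of Theorem \ref{ww}(c) are tight.
\item For a single correspondence $L$, the identity $1_L$ is the canonical class of $\Hom(L,L)$.
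\end{enumerate}
\end{lemma}

\begin{proof}
A change of widths or of almost complex structures has a continuation map with zero curvature. A change between two small Hamiltonians has one with small curvature. So (a) follows from \eqref{energy}. For a fixed quilt, the curvature can be made to tend to zero together with the Hamiltonians at the ends, which gives (b). The two classes in (c) are represented, for narrow middle strips, by the same cochains as the effective class $1_{L_{02}}$. They are therefore effective by (a).

For (d) we may assume $1_L\neq0$, since otherwise the group vanishes. Folding identifies $\Hom(L,L)$ with the ordinary Floer cohomology of $L$ in $M_-^-\times M_+$. As in (a), non-split Hamiltonians on this product may be used. Perturb by a small multiple of a Morse function on $L$ with a single local minimum. The generators are the critical points $x$. With the usual choice of sign, a disc of small area with output $x$ has index equal to the Morse index $i(x)$. So if we normalize $\deg 1_L=0$, then $\delta(x)=i(x)+o(1)$ as the perturbation tends to zero.

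An effective class of degree $\lambda$ is represented by a sum of terms $q^ax$ with
\[ \lambda=i(x)+4ra+o(1)\ \ge\ i(x)-o(1).\]
If $\lambda<0$ there are no such terms. If $\lambda=0$, only the minimum can occur, and its exponent is determined. Hence there is at most one non-zero effective class of degree zero, and $1_L$ is such a class.
\end{proof}

\begin{proposition}\label{rigid}{\rm (Rigidity of tight isomorphisms)} Let $\ul L$ be simple and let $\psi:\ul L\to\ul L'$ be a tight isomorphism. Then $\psi$ is the canonical class of the cyclic sequence $(\ul L,\ul L'^t)$.
\end{proposition}

\begin{proof}
Choose a tight isomorphism $\sigma:L\to\ul L$ from a single correspondence. The map
\[ \Hom(L,L)\to\Hom(\ul L,\ul L'),\qquad \xi\mapsto\psi\,\sigma\,\xi\,\sigma^{-1}\]
is a bijection that shifts degrees by a constant. By Lemma \ref{effective}(b), both it and its inverse preserve effective classes. It therefore takes the canonical class $1_L$ to a canonical class, and the image of $1_L$ is $\psi$.
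\end{proof}

\begin{lemma}\label{simple}{\rm (Simple sequences from short bordisms)} Let $f$ be an admissible function on a short bordism $Y$. If $f$ is reduced, or has at most two critical points, then $\ul L(Y,f)$ is tightly isomorphic to $L(Y)$.
\end{lemma}

\begin{proof}
In either case the union of the first $k$ pieces of $Y$ is short for every $k$. Apply Lemmas \ref{embedded} and \ref{effective} inductively.
\end{proof}

\subsection{Floer field theory in dimension four}

Let $F:W\to S$ be admissible, and let $\ell$ have degree $d$ on the regular fibres. Declare each boundary circle of $S$ to be incoming or outgoing.

\begin{definition}{\rm (Quilt of an admissible map)} The quilt $Q(F)$ has an incoming end at each vertex and an end for each boundary circle. Its seams are the edges. A regular value $p$ is labelled by $M(F^{-1}(p))$. A point of an edge is labelled by $L(F^{-1}(I))$, where $I$ is a small transverse arc.
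\end{definition}

Since isotopic identifications induce the same maps of moduli spaces, these labels form flat families as in Remark \ref{practical}(a).

\begin{proposition}\label{square}{\rm (Invariants of Cerf squares)}
\begin{enumerate}
\item The cyclic sequence at each vertex $v$ has a canonical class $\theta_v$.
\item Let $D$ be any Cerf square. The invariant of the part of $Q(F)$ over $D$, with the classes $\theta_v$ inserted, is a tight isomorphism
\[ \ul L(Y,f_0)\to\ul L(Y,f_1).\]
\item If some $f_t$ is reduced, then $\ul L(Y,f_0)$ is simple.
\end{enumerate}
\end{proposition}

\begin{proof}
Take any Cerf square around $v$ as in Lemma \ref{local}(a). It divides the cyclic sequence at $v$ into $\ul L(Y,f_0)$ and the transpose of $\ul L(Y,f_1)$. By Lemma \ref{simple} both are tightly isomorphic to $L(Y)$. So there is a tight isomorphism between them, and by Proposition \ref{rigid} it is a canonical class. This proves (a). Since the canonical class is unique and the square was arbitrary, it also proves that the one class $\theta_v$ is a tight isomorphism for \emph{every} such square.

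Now let $D$ be a general Cerf square. Its edges are graphs over the $t$-axis, and its vertices occur at distinct times. Each vertex lies in a small subrectangle of the kind just considered. By Theorem \ref{ww}(a) and (b), the invariant of $D$ is a vertical composite of $2$-morphisms, each of which is the horizontal composite of some $\theta_v$ with identities. So it is tight, which is (b). For (c), apply (b) to the part of $D$ up to time $t$ and use Lemma \ref{simple}.
\end{proof}

We define $Z(W,F)$ by inserting $\theta_v$ at every vertex of $Q(F)$ and setting $q=1$. It is a map from the tensor product of the Floer groups of the incoming boundary circles to that of the outgoing ones.

\begin{theorem}\label{invariance}{\rm (Invariants for maps to surfaces)} Let $W$ and $S$ be connected. Then $Z(W,F)$ depends only on the homotopy class of $F$ relative to the boundary. Gluing along boundary circles of $S$ corresponds to composition.
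\end{theorem}

\begin{proof}
An admissible map has connected fibres and so is surjective on $\pi_1$. Thus Theorem \ref{gk} applies. While the homotopy is admissible, the graph moves by an isotopy and the labels are carried along. The canonical classes are preserved by isomorphisms of labels, so the invariant does not change.

Consider a move in a square $D$. The quilts before and after the move are identified outside $D$. By Proposition \ref{square}(b), their parts over $D$ give two tight isomorphisms between the same two sequences. The source sequence is simple by Lemma \ref{local}(b) and Proposition \ref{square}(c). By Proposition \ref{rigid} both isomorphisms equal the canonical class of $\partial D$. The gluing property in Theorem \ref{ww}(a) now gives invariance under the move. It also gives the last assertion.
\end{proof}

\begin{theorem}\label{main}{\rm (Floer field theory in dimension $2+1+1$)} For all coprime $r\ge2$ and $d$, the assignments
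\[ X\mapsto M(X),\qquad (Y,f)\mapsto\ul L(Y,f)\]
extend to a $2$-functor $Z:\Bor\to\Floer$ with coefficients in $\F$.
\end{theorem}

\begin{proof}
Let $W$ be a $2$-morphism from $(Y_0,f_0)$ to $(Y_1,f_1)$. The functions $f_0,f_1$ and the projections of the sides $[0,1]\times X_\pm$ define a map $\partial W\to\partial[0,1]^2$. As the square is contractible, this map extends over $W$, uniquely up to homotopy. By Theorem \ref{gk} it has an admissible extension $F$. Regarding the boundary as outgoing, put
\[ Z(W)=Z(W,F)\in\Hom(\ul L(Y_0,f_0),\ul L(Y_1,f_1)).\]
By Theorem \ref{invariance} this is independent of $F$. It is invariant under diffeomorphisms relative to the boundary, because these pull back admissible maps together with their labels.

Let $W$ and $W'$ be vertically or horizontally composable, and choose admissible maps that are products near the common boundary. Placing the two squares next to each other gives an admissible map on the composite. Its quilt is obtained by gluing $Q(F)$ and $Q(F')$ into the twice-punctured disc that defines the corresponding composition in $\Floer$. So $Z$ respects both compositions.

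On $[0,1]\times Y$ the map $(t,y)\mapsto(t,f(y))$ has parallel seams and no vertices, and so gives the identity. The same holds for the product bordisms that serve as associators and unitors. Finally, the sequence of a composite bordism is the concatenation of the two sequences, up to absorbing graphs of symplectomorphisms, which changes no moduli space.
\end{proof}

\begin{remark}
\begin{enumerate}
\item {\rm (Natural transformations)} By \cite[Theorem 1.1]{MWW}, the assignment $\ul L\mapsto\Phi(\ul L)$ is part of an $A_\infty$ functor from correspondences to functors between extended Fukaya categories. Applying it mod two to $Z(W)$ gives a homotopy class of natural transformations $\Phi(Y_0)\to\Phi(Y_1)$, compatible with vertical composition. This is the structure predicted in \cite[Remark 4.4.3]{WW}.
\item {\rm (Naturality)} Cylinders $[0,1]\times Y$ with different functions at the two ends give a transitive system of isomorphisms between the sequences $\ul L(Y,f)$. Mapping cylinders give an action of the diffeomorphisms of $(Y,\ell)$ relative to the boundary.
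\item {\rm (Cobordism maps)} A connected cobordism between closed three-manifolds, with a framed arc joining its ends along which $\ell$ is trivialized, can be summed along the arc with $[0,1]^2\times T^2$. The result is a $2$-morphism. So the torus-summed groups of \cite[Definition 4.4.1]{WW} are functorial for such cobordisms, in every rank.
\end{enumerate}
\end{remark}

\section{Invariants for closed four-manifolds}\label{closedsec}

Let $W$ be closed and connected, let $c=c_1(\ell)$, and let $\phi$ be a homotopy class of maps $W\to S^2$. Write $x\in H^2(W;\Z)$ for the class dual to a fibre, and suppose that $d=c\cdot x$ is prime to $r$. Theorems \ref{gk} and \ref{invariance} give a diffeomorphism invariant
\[ Z_r(W,c,\phi)\in\F .\]

\subsection{Lefschetz critical points}\label{wrinkle}

Consider a critical point of the form $z^2+w^2$ in oriented coordinates on a ball. Following Lekili \cite{Le}, add a small positive multiple of $\bar z$, cut off away from the origin. After rescaling, the map near the origin becomes
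\[ F(z,w)=z^2+2\bar z+w^2 .\]
Its critical set is the circle $\{|z|=1,\ w=0\}$. This consists of indefinite folds and three cusps, and its image is a triangle around $0$.

Let $X'$ be the fibre over $0$. The part of $X'$ in the ball is the double cover of a disc in the $z$-plane, branched at $0$ and at the three cube roots of $-8$. It is a twice-punctured torus, which replaces an annulus in the outer fibre $X$. If $e^{3i\varphi}=-1$ and $z=\varrho e^{-i\varphi}$, then
\begin{equation}\label{ray}
z^2+2\bar z=(2\varrho-\varrho^2)e^{i\varphi}.
\end{equation}
So along the ray from $0$ to the side of the triangle in direction $\varphi$, the branch points $0$ and $2e^{-i\varphi}$ collide along the segment joining them. The vanishing cycle of this side is the lift of that segment.

Number the sides counterclockwise and call their vanishing cycles $a_1,a_2,a_3$. Let $P$ be the closed torus obtained by filling the two punctures, and let $\lambda_j\subset H^1(P;\R)$ be the annihilator of $a_j$.

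\begin{lemma}\label{index}{\rm (Index of the constant triangle)} The Cauchy--Riemann operator on a disc with three strip-like ends, with values in $H^1(P;\R)\otimes\g$ and with boundary conditions $\lambda_1\otimes\g$, $\lambda_2\otimes\g$, $\lambda_3\otimes\g$ in counterclockwise order, has index zero.
\end{lemma}

\begin{proof}
The curves $a_j$ meet only at the origin. There $dF=2\,d\bar z$ reverses orientation, so $\bar w$ is an oriented coordinate on the fibre. By \eqref{ray} the curve belonging to $\varphi$ has direction $\arg\bar w=-(\pi+\varphi)/2$ modulo $\pi$. Hence the three tangent lines turn clockwise by $\pi/3$ at each step.

The cyclic order of three lines in a symplectic plane is determined by the signs of the pairings of their generators. Poincar\'e duality preserves intersection numbers, so the lines $\lambda_j$ have the same cyclic order as the tangent lines. This is the order of the sides of a Euclidean triangle traversed counterclockwise. The Riemann map onto such a triangle has index zero, and our operator is a direct sum of copies of its linearization.
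\end{proof}

\subsection{Blow-ups and connected sums}

\begin{proposition}\label{blowup}{\rm (Blow-up formula)} If $c$ and $\phi$ are pulled back to $W\#\bCP$, then
\[ Z_r(W\#\bCP,c,\phi)=Z_r(W,c,\phi).\]
\end{proposition}

\begin{proof}
Blow up a point of a regular fibre $X$ of an admissible map. This creates a Lefschetz critical point with null-homotopic vanishing cycle, which we perturb as above. Then $X'=X\#P$, and $\ell$ is trivial over the blown-up ball. The seam label $L_j$ consists of the pairs in $M(X)\times M(X')$ for which $a_j$ has trivial holonomy and the two representations agree away from the summand $P$. For $i\neq j$, the composition of $L_i$ with $L_j^t$ is the diagonal of $M(X)$. It suffices to show that a disc containing the triangle has the same invariant as a disc with no seams, namely the unit of $HF(\Delta_{M(X)})$. We may assume that $M(X)$ is non-empty.

Choose a small Morse function $h$ on $M(X)$ with a single local minimum $m$. At each cusp use the Hamiltonian $h$ on the strip in $M(X)$, and no Hamiltonian on a narrow strip in $M(X')$. By Theorem \ref{ww}(c) and the proof of Lemma \ref{effective}(d), each class $\theta_v$ is represented by the generator $m$.

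At the outgoing end use $3h$. On the outer patch choose a closed one-form $\beta$ that vanishes along the seams, is standard at the three cusps, and is three times the standard form at the outgoing end. As in \cite{AS}, the Hamiltonian term given by $h\beta$ has zero curvature. The constant map at $m$, and at the extension $m'$ of $m$ that is trivial on $P$, is a solution with $\cE=0$. At this solution
\[ T_{m'}M(X')=T_mM(X)\oplus(H^1(P;\R)\otimes\g),\qquad TL_j=\Delta\oplus(\lambda_j\otimes\g).\]
So the linearized operator splits. The first summand is the operator on a sphere with three inputs and one output, all at the minimum, and has index zero. The second has index zero by Lemma \ref{index}.

By \eqref{mono}, an index zero map with inputs $m$ and output $y$ has area $-i(y)/4r$. Since $h$ is small, its energy is negative unless $y=m$, and is then zero. A solution of energy zero is constant on the inner patch, and $h$ is constant along it on the outer patch. So it is the constant solution above. The same argument, with $h$ replaced by its Hessian at $m$, shows that the linearized operator has no kernel. It is therefore surjective. By Remark \ref{practical}(b) the output is $m$, which represents the unit.
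\end{proof}

\begin{theorem}\label{closed}{\rm (Invariants of simply connected four-manifolds)} Let $W$ be closed and simply connected, and let $c,x\in H^2(W;\Z)$ satisfy $x^2=0$ and $\gcd(c\cdot x,r)=1$.
\begin{enumerate}
\item The invariant $Z_r(W,c,x):=Z_r(W,c,\phi)$ is independent of the class $\phi$ with fibre dual to $x$.
\item If $x$ is dual to an embedded sphere, then $Z_r(W,c,x)=0$.
\item If $W$ is $N\#\CP$ or $N\#(S^2\times S^2)$ with $b^+(N)>0$, then $Z_r(W,c,x)=0$ for every primitive $x$.
\end{enumerate}
\end{theorem}

\begin{proof}
By \cite[Theorems 1 and 2]{KMT}, every class of square zero comes from some $\phi$, and $\phi$ is unique if the manifold is simply connected with odd intersection form. So (a) follows by blowing up once and applying Proposition \ref{blowup}.

For (b), project a neighborhood $D^2\times S^2$ of the sphere to one hemisphere. By Theorem \ref{gk} its complement has an admissible map to the other hemisphere. One patch of the resulting quilt is labelled by $M(S^2)=\emptyset$.

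For (c), blow up twice in the first case and once in the second. Either way we obtain $N'\#(S^2\times S^2)$, where $N'=N\#\bCP$ is simply connected and indefinite. The class $x$ is still primitive. It is not characteristic, because it is orthogonal to an exceptional sphere. By Wall \cite[Theorem 3]{Wall}, every primitive non-characteristic class in such a manifold is represented by an embedded sphere. Now apply (b).
\end{proof}

\subsection{Elliptic surfaces}

If the outer fibre $X$ in Section \ref{wrinkle} is a torus, then $M(X)$ is a point. The seam labels are then Lagrangian submanifolds $L_1,L_2,L_3\subset M(X')$, where $L_j$ is the locus on which $a_j$ has trivial holonomy. By Lemma \ref{embedded} any two of them meet transversely in one point. The invariant of a disc containing the triangle is the count of holomorphic triangles with corners at these three points. It is unchanged by Hamiltonian isotopy of the $L_j$, as the three Floer groups are one-dimensional.

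\begin{proposition}\label{node}{\rm (Nodes of elliptic fibrations)} If the vanishing cycle of the Lefschetz critical point is essential in the torus $X$, then this count is $1$, for every line bundle $\ell$ of degree prime to $r$ on $X$.
\end{proposition}

\begin{proof}
We move $L_1$ until the triangle becomes constant. To do so we use that a Dehn twist acts on an open dense set of the moduli space as a Goldman flow; compare \cite{WWex} in rank two.

\smallskip\noindent\emph{Step 1: Coordinates.} Let $e\subset X'$ be the lift of the chord joining the outer endpoints of the segments defining $a_1$ and $a_3$. It is disjoint from $a_2$ and meets $a_1$ once, and $a_3$ is the image of $a_1$ under a Dehn twist along $e$ or its inverse. After compressing $a_2$, the curve $e$ becomes the vanishing cycle in $X$.

Trivialize $\ell$ over the ball, and let $A,B$ be the holonomies along $a_1,e$. Orient $e$ so that the holonomy along $a_3$ is conjugate to $AB^{-1}$. A neighborhood of $a_1\cup e$ is a punctured torus, and so is its complement in $X'$. If $A$ and $B$ commute, the representation on the complement extends to a closed torus. It is then unique up to conjugacy and has central stabilizer, so we may fix it. This identifies the locus $\{[A,B]=1\}\subset M(X')$ with the set of commuting pairs in $G$. For an equivariant map $\psi:G\to G$ put
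\[ L(\psi)=\{A=\psi(B)\},\]
with $B\in G$ as coordinate. Then $L_1=\{A=1\}$ and $L_3=\{A=B\}$.

For a smooth class function $f$, write $\nabla f:G\to\g$ for its left-trivialized gradient. By Goldman \cite{Go}, the Hamiltonian flow of $\pm f(B)$ is $A\mapsto A\exp(t\nabla f(B))$, and it leaves the representation on $X'\setminus e$ unchanged. So it preserves $L_2$, and at time one it takes $L_1$ to $L(\exp\nabla f)$. The Dehn twist $A\mapsto AB$ likewise preserves $L_2$ and takes $L_1$ to $L_3$. Hence each of $L_1$, $L(\exp\nabla f)$ and $L_3$ meets $L_2$ transversely in one point, always with the same coordinate $B_0$. Let $p$ be the point of $L_2\cap L_3$. Since $e$ is essential in $X$, the element $B_0$ has commutator $\zeta^{\pm d}$ with another element of $G$. So its eigenvalues are distinct.

\smallskip\noindent\emph{Step 2: Moving $L_1$ close to $L_3$.} For $\xi\in\g$, let $\nu(\xi)$ be the difference between the largest and smallest eigenvalues of $-i\xi$. This is an invariant norm. The exponential maps $\{\nu<2\pi\}$ diffeomorphically onto an open set $U\subset G$ of full measure, which contains $B_0$. The class function $h=\frac12\operatorname{dist}(1,\cdot)^2$ is Lipschitz, and $\nabla h=\log$ on $U$.

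For small $\eps>0$ there is a smooth class function $\tilde h$ with
\[ \tilde h=h\ \text{ near }\ U_\eps:=\exp\{\nu\le2\pi(1-\eps)\},\qquad \nu(\nabla\tilde h)\le2\pi\ \text{ on }G.\]
To construct it, convolve $h$ with a conjugation-invariant approximate identity. The result satisfies the gradient bound by convexity, and it approximates $h$ in $C^1$ on compact subsets of $U$. Patch it to $h$ with an invariant cutoff supported in $U$. On the support of the cutoff $\nu(\nabla h)$ is bounded away from $2\pi$, so the bound persists.

Put $f=(1-\eps)\tilde h$ and $L'=L(\exp\nabla f)$. At a point of $L'\cap L_3$ we have $B=\exp\nabla f(B)$, and $\nu(\nabla f)\le2\pi(1-\eps)$. Thus $B\in U_\eps$ and $\log B=(1-\eps)\log B$. So $L'$ meets $L_3$ only at $B=1$.

\smallskip\noindent\emph{Step 3: Moving the intersection point to $p$.} Fix an open ball $V=\exp\{\nu<\nu_0\}$ containing $B_0$, with $\nu_0<2\pi$. Fix a diffeomorphism $\sigma$ of $V$, with compact support, such that $\sigma(B_0)=1$. For small $\eps$, the part of $L'$ with $B\in\overline V$ is the image of the corresponding part of $L_3$ under the flow of $h(B)$ for time $\pm\eps$. In a Weinstein neighborhood of $L_3$ it is therefore the graph of $dk_\eps$, where $k_\eps/\eps$ converges smoothly to $\pm h$. The only critical point of $k_\eps$ is $B=1$, and its Hessian there is definite.

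Replace $k_\eps$ by $k_\eps\circ\sigma$, and call the result $L''$. Linear interpolation of the two functions gives a Hamiltonian isotopy from $L'$ to $L''$. It does not meet the rest of $L'$, since for small $\eps$ it takes place where $B\in V$. By construction $L''$ meets $L_3$ only at $p$, transversely. The part of $L''$ with $B\in\overline V$ is $C^1$-close to $L_3$. So it meets $L_2$ in exactly one point, transversely, and this point is $p$. The rest of $L''$ lies in $L'$ and misses $L_2$ by Step 1. Thus any two of $L'',L_2,L_3$ meet only at $p$.

\smallskip\noindent\emph{Step 4: The constant triangle.} At $p$ the space $TL''$ is the graph over $TL_3$ of a small definite form, and $TL_2$ is a fixed complement of $TL_3$. So $(TL'',TL_2,TL_3)$ is a direct sum of copies of one triple of lines, whose cyclic order is determined by the sign of the form.

The same sign governs the triple $(TL',\{\dot B=0\},TL_3)$ at the point $A=B=1$. That triple is the tensor product with $\g$ of the lines
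\[ \dot A=(1-\eps)\dot B,\qquad \dot B=0,\qquad \dot A=\dot B\]
in $H^1(P;\R)$. They remain distinct as $1-\eps$ is deformed to $0$. Since $e$ is parallel to $a_2$ in $P$, they then become $\lambda_1,\lambda_2,\lambda_3$. By Lemma \ref{index}, the constant triangle at $p$ has index zero.

By \eqref{mono} all index zero triangles have zero energy, and so are constant. The linearized operator at $p$ has no kernel, by the energy identity and transversality, so it is surjective. Remark \ref{practical}(b) shows that the count is $1$.
\end{proof}

\begin{theorem}\label{elliptic}{\rm (Invariants of elliptic surfaces)} Let $x_0$ be the fibre class of the elliptic surface $E(n)$, $n\ge1$. Then $Z_r(E(n),c,x_0)=1$ whenever $c\cdot x_0$ is prime to $r$.
\end{theorem}

\begin{proof}
Choose an elliptic fibration with $12n$ nodal fibres and perturb each node as in Section \ref{wrinkle}. The patch outside the triangles is labelled by a point. So the invariant is the product of the $12n$ counts of Proposition \ref{node}.
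\end{proof}

\subsection{Knot surgery}

Let $n\ge2$, and write $E(n)$ as the fibre sum of $E(1)$ and $E(n-1)$, with neck $S^1\times[0,1]\times T^2$. An essential simple closed curve $\gamma\subset\{\frac12\}\times T^2$ gives a rim torus $T_\gamma=S^1\times\gamma$.

Let $K\subset S^3$ be a knot with group $\pi_K$ and meridian $\mu$. Form $Y_K$ from $[0,1]\times T^2$ by replacing a neighborhood of $\gamma$ with the exterior of $K$. Here $\mu$ is glued to a parallel of $\gamma$, and the longitude of $K$ to the meridian of $\gamma$. Replacing the neck by $S^1\times Y_K$ gives the knot surgery $E(n)_K$ of Fintushel and Stern \cite{FS}.

Both sides of the neck are simply connected, so $T_\gamma$ has an immersed dual sphere disjoint from a fibre. It follows that $E(n)_K$ is simply connected and has the intersection form of $E(n)$, and so is homeomorphic to it \cite{Fr}. It also follows that $x_0$ and $T_\gamma$ span a primitive sublattice, so that classes $c$ as in the next theorem exist.

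\begin{theorem}\label{knot}{\rm (Knot surgery formula)} Suppose that $c\cdot x_0$ and $c\cdot T_\gamma$ are prime to $r$, and that the Alexander polynomial $\Delta_K$ vanishes at no $r$-th root of unity. Then
\[ Z_r(E(n)_K,c,x_0)=\prod_{j=1}^{r-1}\Delta_K(\zeta^j)\pmod 2 .\]
\end{theorem}

\begin{proof}
Choose an admissible function $f$ on $Y_K$. Use the map $\mathrm{id}\times f$ on the neck and the perturbed elliptic fibration elsewhere. By Proposition \ref{node}, the invariant equals that of the quilt over the neck. This is an annulus with parallel circular seams, whose two outermost patches are labelled by points.

Over the neck, $\ell$ is the mapping torus of an automorphism of its restriction to $Y_K$. So the labels have a monodromy $\eta$ of finite order. It is multiplication by a character $\chi$ for which $\chi(\mu)=\zeta^{\pm c\cdot T_\gamma}$ is a primitive $r$-th root of unity.

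Use $\eta$-invariant almost complex structures and no Hamiltonian term. By \eqref{glue}, the solutions of energy zero are the fixed points $\rho$ of $\eta$ on $M(Y_K)$. The linearized operator at $\rho$ is $\partial_s+\mathcal D$, acting on sections that are periodic up to $d\eta$. Here $\mathcal D$ is self-adjoint and commutes with $d\eta$, and its kernel is $H^1(Y_K;\rho)$ by \eqref{glue}. Expanding in joint eigenvectors shows that the kernel and cokernel of $\partial_s+\mathcal D$ are both isomorphic to $H^1(Y_K;\rho)^\eta$. In particular the index is zero. By \eqref{mono} and Remark \ref{practical}(b), it suffices to show that these spaces vanish and that the number of fixed points is $\prod_j|\Delta_K(\zeta^j)|$, which is non-zero.

The following count is essentially Kronheimer's \cite{Kr}. The complement of $\gamma$ in $[0,1]\times T^2$ is the product of $\gamma$ with a pair of pants. So $Y_K$ is homotopy equivalent to the union of $T^2$ and the exterior of $K$, with $\gamma$ identified with $\mu$. Trivialize $\ell$ over the exterior. Fix $\rho_0\in R(T^2)$ and put $\Gamma=\rho_0(\mu)$. Since $\rho_0$ is unique up to conjugacy and has central stabilizer,
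\[ M(Y_K)=\{\rho:\pi_K\to G\mid\rho(\mu)=\Gamma\}.\]
Since $H^*(T^2;\rho_0)=0$, the space $H^1(Y_K;\rho)$ consists of the cocycles $\pi_K\to\g$ that vanish on $\mu$.

Choose $C\in G$ with $C\rho_0C^{-1}=\chi\rho_0$. Then $\eta$ acts by $\rho\mapsto C^{-1}(\chi\rho)C$. The relation $C\Gamma C^{-1}=\chi(\mu)\Gamma$ shows that the centralizer of $C$ is a maximal torus $\mathbb T$, on which $\Gamma$ acts as an $r$-cycle. Write
\[ \rho(g)=\tau(g)\,\Gamma^{\operatorname{lk}(g)},\]
where $\operatorname{lk}:\pi_K\to\Z$ is the abelianization. Then $\rho$ is fixed exactly when $\tau$ takes values in $\mathbb T$. So the fixed points are the crossed homomorphisms $\tau:\pi_K\to\mathbb T$ with $\tau(\mu)=1$.

Take a Wirtinger presentation with $k+1$ generators, one of which is $\mu$, and $k$ relations. By Fox calculus these crossed homomorphisms form the kernel of an endomorphism of $\mathbb T^k$. It is given by a square Alexander matrix, of determinant $\Delta_K$ up to a unit, evaluated at $\operatorname{Ad}\Gamma$. The space $H^1(Y_K;\rho)^\eta$ is the kernel of the same matrix on $\operatorname{Lie}(\mathbb T)^k$. The eigenvalues of $\operatorname{Ad}\Gamma$ on $\operatorname{Lie}(\mathbb T)$ are $\zeta,\dots,\zeta^{r-1}$. So this linear map has determinant $\pm\prod_j\Delta_K(\zeta^j)\ne0$, and both claims follow.
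\end{proof}

\begin{corollary}{\rm (Exotic smooth structures)}
\begin{enumerate}
\item For every $r\ge2$, the invariant $Z_r$ distinguishes the homeomorphic manifolds $E(3)$ and $5\CP\#29\bCP$.
\item Let $K$ be a knot for which $\prod_{j=1}^{r-1}\Delta_K(\zeta^j)$ is even and non-zero, for example the trefoil with $r=3$. Then $Z_r$ distinguishes $E(2)_K$ from the $K3$ surface $E(2)$.
\end{enumerate}
\end{corollary}

\begin{proof}
All the signatures are non-zero, so any diffeomorphism preserves orientation. The class $x_0$ is primitive, so (a) follows from Theorems \ref{elliptic} and \ref{closed}(c).

The diffeomorphisms of $E(2)$ realize all isometries that preserve the orientation of positive three-planes \cite{Mat}. These act transitively on the primitive classes of square zero. So by Theorem \ref{elliptic} we have $Z_r(E(2),c,x)=1$ for every primitive $x$ and every allowed $c$. By Theorem \ref{knot} this fails for $E(2)_K$. For the trefoil and $r=3$ the product is $4$.
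\end{proof}

\begin{remark}
\begin{enumerate}
\item {\rm (Dependence on $x$)} On $E(1)=\CP\#9\bCP$, let $c$ be an exceptional class. The invariant is $1$ for the fibre class. It is $0$ for the class of the proper transform of a line through the corresponding point, which is a sphere of square zero. This matches the chamber dependence of Donaldson invariants when $b^+=1$.
\item {\rm (Comparison with gauge theory)} We expect that $Z_r(W,c,x)$ is the mod two reduction of the sum, over $k\in\Z/r$, of the degree zero $U(r)$ Donaldson invariants with first Chern class $c+kx$. When $b^+=1$ these should be taken in the chamber determined by $x$. This would be a four-dimensional form of the Atiyah--Floer conjecture, and we leave it open.
\end{enumerate}
\end{remark}

\end{document}
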